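# Fast exact matrix completion with the optimal number of samples

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that completes a $\mu$-incoherent $n\times n$ matrix of rank $r$ from $O(\mu rn\log n)$ random entries and reaches relative error $\varepsilon$ in time $O(\mu r^2n\log^5 n\log(n/\varepsilon))$. The number of samples is optimal up to a constant factor and does not depend on $\varepsilon$. Neither bound depends on the condition number. We also show that $O(\mu rn\log(1/\varepsilon))$ entries suffice for relative root-mean-square error $\varepsilon$, which is again optimal. Arbitrary additive noise $N$ increases this error by only $O(\|N\|_F)$.

## 1. Results

Fix $M\in\mathbb R^{n_1\times n_2}$ of rank at most $r$, where $1\le r\le\min(n_1,n_2)$. Let $P_*$ and $Q_*$ be the orthogonal projectors onto its column and row spaces. We assume only standard incoherence: for some $\mu\ge1$,
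$$(P_*)_{ii}\le \mu r/n_1,\qquad (Q_*)_{jj}\le\mu r/n_2\qquad\text{for all }i,j.$$
Put
$$n=n_1+n_2,\qquad \rho=\frac{\mu r}{\min(n_1,n_2)},\qquad m=\rho n_1n_2=\mu r\max(n_1,n_2).$$
We write $\Omega\sim\mathrm{Ber}(p)$ if $\Omega$ contains each position independently with probability $p$. The operator $\mathcal P_\Omega$ sets the entries outside $\Omega$ to zero.

Algorithms are given $r,\mu,p$ and keep low-rank matrices in factored form. Time counts operations in exact real arithmetic, including random draws. The SVD of a dense $d\times d$ matrix is charged $O(d^3)$, and is used only for $d=O(r\log n)$. If $p$ is larger than required, we first subsample and do not count the time spent discarding entries.

**Theorem 1 (exact completion).** There are an absolute constant $C$ and a randomized algorithm with the following property. Let $\Omega\sim\mathrm{Ber}(p)$ with $p\ge\min\{1,C\rho\log n\}$. Given $\Omega$ and $\mathcal P_\Omega M$, the algorithm produces matrices $X_0,X_1,\dots$ of rank at most $r$. With probability at least $1-n^{-10}$,
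$$\|X_j-M\|_F\le n^{2-j}\|M\|_F\qquad\text{simultaneously for all }j\ge0,$$
and each iterate costs $O(mr\log^6n)$ time.

Thus a single sample of expected size $O(\mu rn\log n)$ gives every relative accuracy $\varepsilon\in(0,1)$, in time $O(\mu r^2n\log^5n\log(n/\varepsilon))$.

**Theorem 2 (approximate and noisy completion).** There are an absolute constant $C$ and a randomized algorithm with the following property. Fix any matrix $N$, any starting matrix $X_0$ of rank at most $r$, and an integer $T\ge1$. Let $\Omega\sim\mathrm{Ber}(p)$ with $C\rho T\le p\le1$. Given $X_0$, $T$, $\Omega$ and $\mathcal P_\Omega(M+N)$, the algorithm returns a matrix $\widehat M$ of rank at most $r$ with
$$\mathbb E\|\widehat M-M\|_F^2\le4^{-T}\|X_0-M\|_F^2+C\|N\|_F^2 .$$
Its expected running time is $O(mrT\log^5n)$.

### Previous results

The table concerns square matrices and omits constants. Here $\kappa$ is the condition number of $M$. Our $\mu$ is the square of the parameter in [JN].

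| Method | Samples | Time |
|---|---|---|
| Jain–Netrapalli [JN] | $\mu^2r^5n\log^3n$ | $\mu^2r^7n\log^3n\log(1/\varepsilon)$ |
| Kelner–Li–Liu–Sidford–Tian [KLLST], for polylogarithmic $\mu$ | $r^{2+o(1)}n\,\mathrm{polylog}(n/\varepsilon)$ | $r^{3+o(1)}n\,\mathrm{polylog}(n/\varepsilon)$ |
| Cai–Lu–You [CLY], Riemannian gradient descent | $\mu rn\log n\log(n\kappa)$ | $\mu r^2n\log^2(n\kappa)\log(n/\varepsilon)$ |
| [CLY], Riemannian Gauss–Newton | $\mu rn\log n\log(2\mu r\kappa)$ | depends on inner solver |
| Nuclear norm, Ding–Chen [DC] | $\mu rn\log n\log(2\mu r)$ | semidefinite program |
| Nuclear norm, Hariri [H] and Yan et al. [Y+] | $\mu rn\log n$ | semidefinite program |
| **Theorem 1** | $\mu rn\log n$ | $\mu r^2n\log^5n\log(n/\varepsilon)$ |

To our knowledge, Theorem 1 is the first result that attains the optimal sample size in time nearly linear in $n$. It answers the question in the conclusion of [JN] with a near-linear-time algorithm. Compared with [CLY], it removes both the second logarithm in the sample size and all dependence on $\kappa$. Up to logarithms, its running time is $|\Omega|r$, the cost of directly evaluating a rank-$r$ factorization on $\Omega$.

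We have not optimized the constants, which are large, or the logarithms in the running time. For polynomially bounded $\kappa$, the time bound of [CLY] has fewer logarithms than ours.

Theorem 2 improves on two further results:

- Gamarnik, Li and Zhang [GLZ] obtain accuracy $\varepsilon$ from $O(n\log^2(1/\varepsilon))$ samples, for bounded rank and condition number, sampling along random regular graphs.
- For arbitrary noise, [KLLST] obtain error $r^{1.5+o(1)}\|N\|_F$ with high probability, and raise the question of achieving $O(\|N\|_F)$. Theorem 2 achieves this in mean square, and hence with probability $0.99$.

### Optimality

The missed-row argument of Candès and Tao [CT] shows that both sample bounds are sharp. Let $n_1=n_2$, let $1/\rho$ be an integer, and let $p\le1/2$. Let $M$ consist of $r$ disjoint diagonal blocks of side $1/\rho$, where each row of each block is an independent random sign times the all-ones vector. This matrix is $\mu$-incoherent.

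A given row of a block is entirely unobserved with probability $(1-p)^{1/\rho}\ge e^{-2p/\rho}$, and its sign is then independent of the data. So every estimator has mean-square error at least $e^{-2p/\rho}\|M\|_F^2$, and fails to recover $M$ with probability at least $\frac12e^{-2p/\rho}$. Relative root-mean-square error $\varepsilon$ therefore needs $p\ge\rho\log(1/\varepsilon)$, and the conclusion of Theorem 1 needs $p=\Omega(\rho\log n)$.

### Approach

Sections 3–6 halve the root-mean-square error using $O(m)$ fresh samples, with no logarithmic factor. At this density the sampling noise need not be small in operator norm. We show instead that it has small total correlation with any family of test matrices that is spread over the rows and columns. We then construct such a family greedily.

Section 7 reuses the same $O(\log n)$ batches of samples indefinitely. We randomize the current iterate so that its distribution nearly forgets the samples. This increases the error by a polynomial factor, but the next pass decreases it by a larger one.

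Several ingredients have precedents.

- Guédon and Vershynin [GV] use Grothendieck's inequality to avoid logarithms for sparse random matrices.
- Discarding heavy rows appears in [KMO] and [KLLST].
- Our reweighting is in the spirit of positive semidefinite programming solvers [ALO].
- Shrinking before a greedy step is the relaxed greedy method [BCDD].
- Reusing randomness after a perturbation is an idea of Saks and Zhou [SZ]. Our perturbation resembles the private range finder of Hardt and Roth [HR].
- Crossing large spectral gaps by a local iteration on fixed samples is an idea of [JN].

## 2. Preliminaries

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, $\|\cdot\|_*$ for the nuclear norm, and $x(i)$ for row $i$ of a matrix $x$. All projectors are orthogonal. A projector is *$\beta$-flat* if its diagonal entries are at most $\beta$. Thus $P_*$ and $Q_*$ are $\rho$-flat.

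Note that $\rho\ge r/n$ and $nr\le2m$. If $C\rho\log n\ge1$ in Theorem 1, all of $M$ is observed, and Gaussian elimination factors it in time $O(n_1n_2r)=O(mr\log n)$. In every other case of either theorem, taking $C$ large lets us assume that $n$ exceeds any given absolute constant.

For projectors $P,Q$, define complementary projections on matrices by
$$\mathcal T_{P,Q}^\perp B=(I-P)B(I-Q),\qquad \mathcal T_{P,Q}B=B-\mathcal T^\perp_{P,Q}B.$$
Then
$$\|\mathcal T_{P,Q}(e_ie_j^\top)\|_F^2\le P_{ii}+Q_{jj}.\tag{1}$$
Let $[B]_r$ be a best rank-$r$ approximation of $B$. Since $\|[B]_r-B\|_F\le\|M-B\|_F$,
$$\|[B]_r-M\|_F\le2\|B-M\|_F.\tag{2}$$

We use four standard inequalities.

**(F1) Little Grothendieck inequality** [P]. Let $\|W\|_{\infty\to2}$ be the maximum of $|W\sigma|$ over sign vectors $\sigma$. For every matrix $V$,
$$\|WV\|_F^2\le\tfrac\pi2\|W\|_{\infty\to2}^2\max_j|V(j)|^2 .$$

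**(F2) Symmetrization and contraction** [LT, Lemma 6.3 and Theorem 4.12]. For independent square-integrable random vectors $w_j$ and independent uniform signs $\sigma_j$,
$$\mathbb E\sup_{|z|\le1}\Big(\sum_j\big(|\langle w_j,z\rangle|-\mathbb E|\langle w_j,z\rangle|\big)\Big)^2\le16\,\mathbb E\Big|\sum_j\sigma_jw_j\Big|^2=16\sum_j\mathbb E|w_j|^2.$$

**(F3) Lieb–Thirring inequality** [B, Chapter IX]. For positive semidefinite $D,S$ and an integer $\ell\ge1$,
$$\operatorname{tr}\big((DSD)^\ell\big)\le\operatorname{tr}(D^{2\ell}S^\ell).$$

**(F4) Matrix Bernstein inequality** [T, Theorem 1.4]. Let $S_k$ be independent, centered, symmetric $d\times d$ matrices with $\|S_k\|\le L$ and $\|\sum_k\mathbb ES_k^2\|\le v$. Then
$$\Pr\Big(\Big\|\sum_kS_k\Big\|\ge t\Big)\le2d\exp\Big(-\frac{t^2/2}{v+Lt/3}\Big).$$

**Batches.** If $bq\le p$, a $\mathrm{Ber}(p)$ sample yields $b$ independent $\mathrm{Ber}(q)$ samples, which we call batches. First thin the sample to rate $1-(1-q)^b$. Then give each remaining position a membership vector drawn from $\mathrm{Bernoulli}(q)^b$ conditioned to be nonzero. Generating only the nonzero coordinates takes $O(\log n)$ time per batch element.

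## 3. A noise bound without logarithms

An *atom* is a pair $(x,y)$ of matrices with $n_1$ and $n_2$ rows respectively, equally many columns, and $\|x\|_F,\|y\|_F\le1$. A finite family of atoms $(x_s,y_s)$ puts *load* $\sum_s|x_s(i)|^2$ on row $i$ and load $\sum_s|y_s(j)|^2$ on column $j$.

**Lemma 3.** Let $W$ have independent centered entries, with $v=\mathbb E\|W\|_F^2<\infty$. There is a random variable $\Delta\ge0$ with $\mathbb E\Delta^2\le160v$ such that, for every $\beta$ and every family of atoms with all loads at most $\beta$,
$$\sum_s\langle W,x_sy_s^\top\rangle^2\le\beta\Delta^2 .$$
The family may depend on $W$.

*Proof.* Put $v_{ij}=\mathbb EW_{ij}^2$, $a_i=\sum_jv_{ij}$ and $b_j=\sum_iv_{ij}$. Discard rows and columns of zero variance. Write $W=W_1+W_2$, where $W_1$ keeps the entries with $a_i\le b_j$.

The columns $w_j$ of $W_1$ are independent. For $|z|\le1$, Cauchy–Schwarz gives
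$$\sum_j\mathbb E|\langle w_j,z\rangle|\le\sum_j\Big(\sum_{i:\,a_i\le b_j}v_{ij}z_i^2\Big)^{1/2}\le\Big(\sum_jb_j\Big)^{1/2}\Big(\sum_iz_i^2\sum_{j:\,b_j\ge a_i}\frac{v_{ij}}{b_j}\Big)^{1/2}\le\sqrt v.$$
Since $\|W_1\|_{\infty\to2}=\sup_{|z|\le1}\sum_j|\langle w_j,z\rangle|$, (F2) yields
$$\mathbb E\|W_1\|_{\infty\to2}^2\le(\sqrt v+4\sqrt v)^2=25v.$$
The same argument applies to $W_2^\top$. Set $\Delta^2=\pi(\|W_1\|_{\infty\to2}^2+\|W_2^\top\|_{\infty\to2}^2)$, so that $\mathbb E\Delta^2\le50\pi v\le160v$.

Every atom satisfies
$$\langle W,x_sy_s^\top\rangle^2\le2\|W_1y_s\|_F^2+2\|W_2^\top x_s\|_F^2 .$$
Sum over $s$ and apply (F1) to the concatenations $[y_1\ y_2\ \cdots]$ and $[x_1\ x_2\ \cdots]$. Their squared row norms are the loads. ∎

## 4. Finding one atom

Let $C_0=10^4$.

**Lemma 4.** Let $t,\beta>0$ and $\|B\|_F\le2nt$. There is a randomized procedure $\mathrm{Find}(B,t,\beta)$ that uses $O(\log^4n)$ products of $B$ or $B^\top$ with a vector and $O(n\log^4n)$ further operations. It returns an atom or "none", with the following guarantees.

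**(a)** A returned atom has $O(\log n)$ columns, has loads at most $\beta$, puts no load on zero rows or columns of $B$, and satisfies $\langle B,xy^\top\rangle\ge t$.

**(b)** Outside an event of probability $n^{-2}$, the answer "none" is *correct*, meaning that $u^\top Bv\le C_0t$ whenever $|u|,|v|\le1$ and $\|u\|_\infty^2,\|v\|_\infty^2\le\beta$.

*Procedure.* Let $\ell$ be the least even integer with $\ell\ge\log_2n$. Let $k=\lceil C'\log n\rceil$ for a large absolute constant $C'$. Start with row weights $a_i=1$ and column weights $b_j=1$, and write $D_a,D_b$ for the corresponding diagonal matrices. Perform at most $\lceil1024\ell\log n\rceil+2$ of the following rounds, and return "none" if they run out.

1. Put $F=D_a^{-1/2}BD_b^{-1/2}$ and draw a standard Gaussian matrix $\Gamma\in\mathbb R^{n_2\times k}$. Let $y$ be $(F^\top F)^{\ell/2}\Gamma$, scaled to Frobenius norm one. Put $\xi=\|Fy\|_F$ and $x=Fy/\xi$. If $\xi\le2t$, return "none". Also return "none" if the scaling is impossible, which almost surely means $B=0$.

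2. Define the heavy sets
$$I=\{i:|x(i)|^2>\beta a_i\xi/(2t)\},\qquad J=\{j:|y(j)|^2>\beta b_j\xi/(2t)\}.$$
Obtain $x',y'$ from $x,y$ by zeroing the rows in $I,J$ respectively. Put
$$\tilde x=\sqrt{2t/\xi}\,D_a^{-1/2}x',\qquad\tilde y=\sqrt{2t/\xi}\,D_b^{-1/2}y'.$$
If $\langle B,\tilde x\tilde y^\top\rangle\ge t$, return $(\tilde x,\tilde y)$.

3. If $\|x-x'\|_F\ge\|y-y'\|_F$, multiply $a_i$ by $2^{1/\ell}$ for all $i\in I$. Otherwise multiply $b_j$ by $2^{1/\ell}$ for all $j\in J$.

*Proof.* The cost and (a) follow from the construction, since the weights are at least one and $\xi>2t$ in step 2.

For (b), assume $B\ne0$. Use the chi-squared tail bound and a union bound. With probability at least $1-n^{-2}$, in every round, every squared row norm of $(F^\top F)^{\ell/2}\Gamma$ and of $F(F^\top F)^{\ell/2}\Gamma$ lies between $2/3$ and $4/3$ times its conditional mean. Assume this event.

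Put $\Phi=\operatorname{tr}(F^\top F)^\ell$, $\Psi=\operatorname{tr}(F^\top F)^{\ell+1}$ and $\varphi=\Phi^{1/(2\ell)}$. Hölder's inequality gives $\Psi\ge n^{-1/\ell}\Phi^{1+1/\ell}\ge\varphi^2\Phi/2$. Hence $\xi^2\ge\Psi/(2\Phi)\ge\varphi^2/4$, and
$$\xi\le\|F\|\le\varphi\le2\xi.\tag{3}$$
Moreover,
$$|y(j)|^2\le\frac{2[(F^\top F)^\ell]_{jj}}\Phi,\qquad|x(i)|^2\le\frac{2[(FF^\top)^{\ell+1}]_{ii}}\Psi\le\frac{4[(FF^\top)^\ell]_{ii}}\Phi.\tag{4}$$

Suppose step 3 is reached. Then $\langle F,x'y'^\top\rangle<\xi/2$, whereas $\langle F,xy^\top\rangle=\xi$. So
$$\xi/2<\|F\|\big(\|x-x'\|_F+\|y-y'\|_F\big).$$
By (3), the larger of these two Frobenius norms exceeds $1/8$. Suppose it is the first; the other case is the same. The update replaces $F$ by $DF$, where the diagonal matrix $D^{2\ell}$ equals $1/2$ on $I$ and $1$ elsewhere. By (F3) and (4), the new value of $\Phi$ is at most
$$\Phi-\tfrac12\sum_{i\in I}[(FF^\top)^\ell]_{ii}\le(1-1/512)\,\Phi .$$
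Thus each update multiplies $\varphi$ by at most $e^{-1/(1024\ell)}$. Initially $\varphi\le\|B\|_F\le2nt$, and $\varphi>2t$ before every update. So the rounds do not run out.

By the definition of $I$ and (3), we have $\sum_{i\in I}a_i\le2t/(\beta\xi)\le4t/(\beta\varphi)$, and likewise for $J$. Since $2^{1/\ell}-1\le1/\ell$, one update increases the total weight by at most $4t/(\ell\beta\varphi)$. Summing backwards from the last update, the total increase is at most
$$\frac2{\ell\beta}\sum_{h\ge0}e^{-h/(1024\ell)}\le\frac{2050}\beta .$$
For $u,v$ as in (b), it follows that $\sum_ia_iu_i^2\le2051$ and $\sum_jb_jv_j^2\le2051$. When step 1 returns "none", (3) gives $\|F\|\le4t$. Therefore $u^\top Bv\le4\cdot2051\,t\le C_0t$. ∎

## 5. Greedy pursuit with a load budget

The next lemma makes progress on the incoherent part of an arbitrary matrix. It treats all singular-value scales with one batch.

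**Lemma 5.** There is an absolute constant $c>0$ with the following property. Fix a matrix $R$, a number $\zeta\in(0,1]$ and $\beta\ge r/n$. Let $\Lambda\sim\mathrm{Ber}(q)$ with $q\ge1500\beta/\zeta^2$. From $\mathcal P_\Lambda R$, in time $O((|\Lambda|+nr)r\log^5n)$, one can compute a matrix $G$ with factors of width $O(r\log n)$ such that
$$\mathbb E\|R-G\|_F^2\le(1+\zeta)\|R\|_F^2-c\|PRQ\|_F^2$$
for all fixed $\beta$-flat projectors $P,Q$ of rank at most $r$. The procedure does not know $P$ or $Q$.

*Procedure.* Put $Y=q^{-1}\mathcal P_\Lambda R$, $K=1/\zeta$, $H=\lceil\log_2n\rceil$ and $t_h=2^{-h}\|Y\|_F$. Start with $G=0$ and $S=0$. A row or column becomes *dead* once the accepted atoms put load at least $K\beta$ on it. At each level $h=0,\dots,H$, repeat the following.

1. If $S\ge rt_h^2$, stop the whole procedure.
2. Let $B$ be $Y-G$ with its dead rows and columns zeroed. Call $\mathrm{Find}(B,t_h,\beta)$.
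3. If an atom $(x,y)$ is returned, accept it: add $t_hxy^\top$ to $G$ and add $t_h^2$ to $S$. Otherwise declare level $h$ *complete* and move to the next level.

Return $G$.

*Proof.* Let $(x_s,y_s)$ be the accepted atoms and $\tau_s$ their thresholds, so that $S=\sum_s\tau_s^2$. By Lemma 4(a), their loads are at most $(K+1)\beta$. Each atom decreases $\|Y-G\|_F^2$ by at least $\tau_s^2$. Hence $\|B\|_F\le\|Y\|_F\le2nt_h$ at every call, as Lemma 4 requires.

*Cost.* Up to the first accepted atom there are $O(\log n)$ calls, in which a product with $B$ costs $O(|\Lambda|+n)$. From then on, step 1 permits at most $r$ atoms and $O(\log(2r))$ levels. In these calls a product costs $O(|\Lambda|+nr\log n)$. This gives the stated time. There are at most $r+H+1\le n$ calls in all, so with probability at least $1/2$ every "none" is correct.

*The error decreases by about $S$.* Let $W=Y-R$ and take $\Delta$ from Lemma 3. Then
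$$\mathbb E\Delta^2\le160\|R\|_F^2/q,\qquad\mathbb E\|Y\|_F^2=\|R\|_F^2/q.\tag{5}$$
Put $w_s=\langle W,x_sy_s^\top\rangle$. Just before atom $s$ is added, $\langle R-G,x_sy_s^\top\rangle\ge\tau_s-w_s$. Adding it therefore increases $\|R-G\|_F^2$ by at most
$$-\tau_s^2+2\tau_sw_s\le-\tau_s^2/2+2w_s^2.$$
By Lemma 3, in every run,
$$\|R-G\|_F^2\le\|R\|_F^2-S/2+2(K+1)\beta\Delta^2.\tag{6}$$

*A lower bound on $S$.* Assume every "none" is correct. Take a compact SVD $PRQ=\sum_k\sigma_ku_kv_k^\top$. It has at most $r$ terms, $u_k^\top Rv_k=\sigma_k$, and the family $(u_k,v_k)$ has loads at most $\beta$. Divide the indices into three classes:

- $k$ is *large* if $\sigma_k\ge4C_0t_0$;
- $k$ *belongs to level $h$* if that level is complete and $2C_0t_h\le\sigma_k<4C_0t_h$;
- all remaining indices are *small*.

For large $k$ we have $|u_k^\top Yv_k|\le t_0\le\sigma_k/2$, so $|u_k^\top Wv_k|\ge\sigma_k/2$. Lemma 3 gives
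$$\sum_{k\text{ large}}\sigma_k^2\le4\beta\Delta^2.\tag{7}$$

If step 1 stops the procedure at level $h$, each small $\sigma_k$ is below $4C_0t_h$, and $rt_h^2\le S$. Otherwise each small $\sigma_k$ is below $2C_0\|Y\|_F/n$. In both cases,
$$\sum_{k\text{ small}}\sigma_k^2\le16C_0^2S+4C_0^2\beta\|Y\|_F^2.\tag{8}$$

For a complete level $h$, let $Z_h$ be the sum of $\sigma_ku_kv_k^\top$ over the indices belonging to it. Let $G_h$ be the value of $G$ at the end of that level. Let $\tilde Z_h$ be $Z_h$ with the rows and columns dead at that time zeroed. Put
$$Z=\sum_hZ_h,\qquad\tilde Z=\sum_h\tilde Z_h,\qquad z=\|Z\|_F.$$
Then
$$z^2=\langle R,Z\rangle=\sum_h\langle Y-G_h,\tilde Z_h\rangle+\sum_h\langle G_h,\tilde Z_h\rangle-\langle W,\tilde Z\rangle+\langle R,Z-\tilde Z\rangle.\tag{9}$$
We bound the four terms.

(i) If $k$ belongs to level $h$, the last call at that level gives $u_k^\top Bv_k\le C_0t_h\le\sigma_k/2$. So the first term is at most $z^2/2$.

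(ii) We have $\|\tilde Z_h\|\le4C_0t_h$ and $\|G_h\|_*\le\sum_{s:\tau_s\ge t_h}\tau_s$. So the second term is at most
$$4C_0\sum_s\tau_s\sum_{h:\,t_h\le\tau_s}t_h\le8C_0S.$$

(iii) Zeroing coordinates of $u_k,v_k$ does not increase norms or loads. By Cauchy–Schwarz and Lemma 3, $|\langle W,\tilde Z\rangle|\le z\sqrt\beta\,\Delta$.

(iv) Split $Z_h-\tilde Z_h$ into its dead rows and a remainder supported on dead columns. Every row and column of $Z_h=PZ_hQ$ has norm at most $4C_0t_h\sqrt\beta$. If row $i$ dies during level $h(i)$, it appears in the dead-row parts only for $h\ge h(i)$. So row $i$ of their sum has norm at most $8C_0t_{h(i)}\sqrt\beta$. This row received load at least $K\beta$ from atoms with $\tau_s\ge t_{h(i)}$. Therefore
$$K\beta\sum_{i\text{ dead}}t_{h(i)}^2\le\sum_s\tau_s^2\|x_s\|_F^2\le S .$$
The sum of the dead-row parts thus has Frobenius norm at most $8C_0\sqrt{S/K}$. The same argument, applied to columns, bounds the sum of the remainders. So the fourth term is at most
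$$16C_0\|R\|_F\sqrt{S/K}\le8C_0S+8C_0\|R\|_F^2/K.$$

Insert these bounds in (9) and use $z\sqrt\beta\Delta\le z^2/4+\beta\Delta^2$. This gives
$$z^2\le64C_0S+4\beta\Delta^2+32C_0\|R\|_F^2/K.$$
Adding (7) and (8), and setting $C_1=17C_0^2$, we obtain
$$\|PRQ\|_F^2\le C_1\big(S+\beta\Delta^2+\beta\|Y\|_F^2+\zeta\|R\|_F^2\big).$$

*Conclusion.* The last inequality holds with probability at least $1/2$, and its right side is always nonnegative. By (5),
$$\mathbb ES\ge\frac{\|PRQ\|_F^2}{2C_1}-\Big(\zeta+\frac{161\beta}q\Big)\|R\|_F^2 .$$
Taking expectations in (6) gives
$$\mathbb E\|R-G\|_F^2\le\Big(1+\frac\zeta2+\frac{721\beta}{\zeta q}\Big)\|R\|_F^2-\frac{\|PRQ\|_F^2}{4C_1}.$$
This proves the lemma with $c=1/(4C_1)$. ∎

## 6. Halving the error with $O(m)$ samples

The current iterate need not be incoherent. We first modify it, without using samples, so that its error is nearly the sum of two pieces that can be estimated.

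**Lemma 6.** Let $X$ have rank at most $r$, let $\delta=\|X-M\|_F$, and let $\eta\in(0,1]$. In time $O(nr^2)$, without knowing $\delta$, one can compute a matrix $X'$ of rank at most $3r$ and $(4\rho/\eta^2)$-flat projectors $P,Q$ of rank at most $r$ such that:

**(a)** $\|M-X'\|_F\le5\delta$.

**(b)** There exist $(9\rho/\eta^4)$-flat projectors $P',Q'$ of rank at most $r$, and a matrix $Z=P'ZQ'$, with
$$\|Z\|_F\le4\delta,\qquad\|\mathcal T^\perp_{P,Q}(M-X')-Z\|_F\le8\eta\delta .$$

*Proof.* For a matrix $B$, let $\Pi(B)$ project onto its left singular vectors with singular value at least $\eta$. Then $\Pi(B)\preceq BB^\top/\eta^2$, and
$$\Pi(B)_{ii}\le|B(i)|^2/\eta^2,\qquad\|(I-\Pi(B))B\|\le\eta.\tag{10}$$

Take a compact SVD $X=U\Sigma V^\top$ with $\sigma_1\ge\sigma_2\ge\cdots$. In each row of $U$, keep the longest initial segment of norm at most $2\sqrt\rho$ and zero the rest. Call the result $\tilde U$, and define $\tilde V$ in the same way. Set
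$$P=\Pi(\tilde U),\qquad Q=\Pi(\tilde V),\qquad X'=X-\mathcal T_{P,Q}^\perp(X-\tilde U\Sigma\tilde V^\top).$$
The flatness of $P,Q$ follows from (10).

For the analysis put $\bar U=P_*U$ and $\bar V=Q_*V$. Their rows have norm at most $\sqrt\rho$. We claim that
$$\|(\tilde U-\bar U)\Sigma\|_F\le\sqrt2\,\delta,\qquad\|(\tilde V-\bar V)\Sigma\|_F\le\sqrt2\,\delta.\tag{11}$$
Let $D=U-\bar U$, so that $\|D\Sigma\|_F=\|(I-P_*)X\|_F\le\delta$. On the entries that were kept, $\tilde U-\bar U$ equals $D$.

Suppose row $i$ is zeroed from position $k$ onward. The first $k$ entries of $U(i)$ have norm greater than $2\sqrt\rho$, so those of $D(i)$ have norm greater than $\sqrt\rho$. Hence $|D(i)\Sigma|\ge\sigma_k\sqrt\rho$. On the zeroed positions, $(\tilde U-\bar U)(i)\Sigma$ agrees with $-\bar U(i)\Sigma$ and has norm at most $\sigma_k\sqrt\rho$. Thus $|(\tilde U-\bar U)(i)\Sigma|^2\le2|D(i)\Sigma|^2$ for every $i$. This proves (11) for $U$, and the proof for $V$ is the same.

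Let $F=\mathcal T^\perp_{P,Q}(M-X')=\mathcal T^\perp_{P,Q}(M-\tilde U\Sigma\tilde V^\top)$. Since $\bar U\Sigma\bar V^\top=P_*XQ_*$,
$$M-\tilde U\Sigma\tilde V^\top=P_*B-(\tilde U-\bar U)\Sigma\tilde V^\top,\qquad B=(M-X)Q_*-U\Sigma(\tilde V-\bar V)^\top .$$
By (11) and $\|\tilde V^\top(I-Q)\|\le\eta$, we get
$$F=(I-P)P_*B(I-Q)+F',\qquad\|B\|_F\le(1+\sqrt2)\delta,\qquad\|F'\|_F\le\sqrt2\,\eta\delta.\tag{12}$$
In particular $\|F\|_F\le4\delta$. Since $M-X'=\mathcal T_{P,Q}(M-X)+F$, part (a) follows.

The rows of $(I-P)P_*$ have norm at most $\sqrt\rho+2\sqrt\rho/\eta\le3\sqrt\rho/\eta$. So $P'=\Pi((I-P)P_*)$ is $(9\rho/\eta^4)$-flat and has rank at most $r$. By (10) and (12), $\|(I-P')F\|_F\le4\eta\delta$.

The construction is symmetric under transposition, so $Q'=\Pi((I-Q)Q_*)$ has the same flatness and rank bounds and satisfies $\|F(I-Q')\|_F\le4\eta\delta$. Take $Z=P'FQ'$. ∎

**Proposition 7.** Fix $A=M+N$ and a matrix $X$ of rank at most $r$. Using $O(1)$ independent batches of entries of $A$, each of rate $q=O(\rho)$, one can compute a matrix $X_+$ of rank at most $r$ with
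$$\mathbb E\|X_+-M\|_F^2\le\tfrac14\|X-M\|_F^2+O(\|N\|_F^2).$$
If the batches have total size $m'$, the time is $O((m'+nr)r\log^5n)$ in every run. All implied constants are absolute.

*Procedure.* Let $\eta\in(0,1)$ be an absolute constant chosen below. Put
$$\gamma=\eta^2,\qquad\zeta=\gamma/2,\qquad\beta=9\rho/\eta^4,\qquad q=1500\beta/\zeta^2.$$
Let $L$ be the least positive integer with $(1-\gamma/2)^L\le\gamma$. Use batches $\Lambda_0,\dots,\Lambda_L$.

1. Compute $X',P,Q$ by Lemma 6, and write $\mathcal T=\mathcal T_{P,Q}$.
2. Set $X''=X'+q^{-1}\mathcal T\mathcal P_{\Lambda_0}(A-X')$.
3. Set $J_0=0$. For $s=1,\dots,L$, apply Lemma 5 with batch $\Lambda_s$ to
$$R_s=A-X''-(1-\gamma)J_{s-1}.$$
Call its output $G_s$, and set $J_s=(1-\gamma)J_{s-1}+G_s$.
4. Return $X_+=[X''+J_L]_r$.

*Proof.* All factors have width $O(r\log n)$, so the time bound follows from Lemma 5.

Let $\delta=\|X-M\|_F$, $\nu=\|N\|_F$ and $E=A-X''$. Take $P',Q',Z$ from Lemma 6; they do not depend on the batches. With $W=(q^{-1}\mathcal P_{\Lambda_0}-I)(A-X')$,
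$$E=\mathcal T^\perp(M-X')+\mathcal T^\perp N-\mathcal TW .$$
The entries of $W$ are independent and centered. By (1),
$$\mathbb E\|\mathcal TW\|_F^2\le\frac{8\rho}{\eta^2q}\|A-X'\|_F^2\le\eta^2(5\delta+\nu)^2.$$
Together with Lemma 6(b), this gives
$$\big(\mathbb E\|E-Z\|_F^2\big)^{1/2}\le13\eta\delta+2\nu.\tag{13}$$

Put $E_s=E-J_s$. Then $E_s=R_s-G_s$ and
$$R_s-\gamma Z=(1-\gamma)E_{s-1}+\gamma(E-Z).$$
Let $z_s=\|P'R_sQ'\|_F$. By convexity and $Z=P'ZQ'$,
$$\|R_s\|_F^2\le\|R_s-\gamma Z\|_F^2+2\gamma\langle R_s,Z\rangle\le(1-\gamma)\|E_{s-1}\|_F^2+\gamma\|E-Z\|_F^2+2\gamma z_s\|Z\|_F .$$
Conditionally on the past, Lemma 5 bounds the mean of $\|E_s\|_F^2$ by $(1+\zeta)\|R_s\|_F^2-cz_s^2$. We have
$$(1+\zeta)(1-\gamma)\le1-\gamma/2,\qquad4\gamma z_s\|Z\|_F-cz_s^2\le4\gamma^2\|Z\|_F^2/c.$$
Therefore
$$\mathbb E\|E_s\|_F^2\le(1-\gamma/2)\,\mathbb E\|E_{s-1}\|_F^2+2\gamma\,\mathbb E\|E-Z\|_F^2+4\gamma^2\|Z\|_F^2/c.$$
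Iterate this, and then use (13) and $\|Z\|_F\le4\delta$:
$$\mathbb E\|E_L\|_F^2\le\gamma\,\mathbb E\|E\|_F^2+4\,\mathbb E\|E-Z\|_F^2+8\gamma\|Z\|_F^2/c\le C_2(\eta^2\delta^2+\nu^2).$$
Here $C_2\ge1$ is an absolute constant that does not depend on $\eta$.

Finally, $X''+J_L-M=N-E_L$. By (2),
$$\mathbb E\|X_+-M\|_F^2\le8C_2\eta^2\delta^2+8(C_2+1)\nu^2.$$
Choose $\eta^2=1/(32C_2)$. ∎

**Proof of Theorem 2.** Form $(L+1)T$ independent batches of rate $q$, which is possible when $C$ is large. Apply Proposition 7 $T$ times, each time with new batches and conditionally on the past. Summing the geometric series gives the error bound. The expected total batch size is $O(mT)$, which gives the time bound. ∎

## 7. Reusing the samples: proof of Theorem 1

We may assume $p=C\rho\log n<1$. In particular $1/p\le n$.

Let $T$ be the least integer with $4^T\ge n^{85}$. From $\Omega$, draw once the batches needed by Theorem 2 with this $T$. Let $\omega$ denote $\Omega$ together with these batches. Write $\mathcal A_\omega(X)$ for the output of that algorithm when it starts at $X$ and uses these batches and fresh internal randomness.

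Put $\mathcal T_*=\mathcal T_{P_*,Q_*}$ and $\mathcal H=I-p^{-1}\mathcal P_\Omega$, so that $\|\mathcal H\|\le n$. Call $\omega$ *good* if $\Omega$ and the batches have total size at most twice its mean, and
$$\|\mathcal T_*\mathcal H\mathcal T_*\|\le1/4.\tag{14}$$
With $w_{ij}=\mathcal T_*(e_ie_j^\top)$,
$$\mathcal T_*\mathcal H\mathcal T_*=\sum_{i,j}\big(1-p^{-1}\mathbf 1_{(i,j)\in\Omega}\big)\,w_{ij}\otimes w_{ij}.$$
By (1) and $\sum_{i,j}w_{ij}\otimes w_{ij}=\mathcal T_*$, (F4) applies with both parameters equal to $2\rho/p$ and $d\le n^2$. Together with a scalar Chernoff bound, this shows that $\omega$ is good with probability at least $1-2n^{-12}$ when $C$ is large. Inequality (14) implies
$$\|F\|_F\le2\sqrt n\,\|\mathcal P_\Omega F\|_F\qquad\text{whenever }F=\mathcal T_*F.\tag{15}$$

The algorithm maintains a bound $\delta$ on the error and divides it by $n$ in each epoch. Call a scale $\delta>0$ *critical* if $M$ has a singular value in $[n^{-6}\delta,\,2n^5\delta]$. The algorithm does not need to know which scales are critical.

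### 7.1 A local step with a test

Define $\mathrm{Local}(X,\delta)$ as follows. Let $\bar X=U\Sigma V^\top$ be the part of the SVD of $X$ with singular values at least $n^5\delta$; it may be zero. Put $P=UU^\top$, $Q=VV^\top$ and $\mathcal T=\mathcal T_{P,Q}$. Starting from $Z_0=\bar X$, perform $\lceil4\log_2n\rceil$ iterations of
$$Z_{s+1}=Z_s+p^{-1}\mathcal T\mathcal P_\Omega(M-Z_s).$$
Let $Z$ be the last iterate. *Accept*, and return $[Z]_r$, if
$$\|Z-\bar X\|_F\le2\delta\quad\text{and}\quad\|\mathcal P_\Omega(Z-M)\|_F\le n^{-3}\delta.$$
Otherwise reject. All iterates lie in the range of $\mathcal T$, so the cost is $O((|\Omega|r+nr^2)\log n)$.

**Lemma 8.** Suppose (14) holds and $\|X-M\|_F\le\delta$.

**(a)** If Local accepts, its output is within $\delta/n$ of $M$ in Frobenius norm.

**(b)** If $\delta$ is not critical, Local accepts.

*Proof.* Put $\theta=n^{-5}$. From $U=XV\Sigma^{-1}$ and $\|(I-P_*)X\|_F\le\delta$ we get $\|(I-P_*)P\|\le\theta$. Likewise $\|Q(I-Q_*)\|\le\theta$. Since $\mathcal TB=PB+(I-P)BQ$,
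$$\|\mathcal T_*^\perp\mathcal T\|\le2\theta,\qquad\|\mathcal T\mathcal H\mathcal T\|\le\tfrac14+4\theta n\le\tfrac12.\tag{16}$$

(a) The matrix $\mathcal T_*^\perp\bar X=(I-P_*)XQ(I-Q_*)$ has Frobenius norm at most $\theta\delta$. The first test and (16) then give $\|\mathcal T_*^\perp(Z-M)\|_F\le5\theta\delta$. Apply (15) to $\mathcal T_*(Z-M)$ and use the second test:
$$\|Z-M\|_F\le2\sqrt n\,(n^{-3}+5\theta)\delta+5\theta\delta\le\delta/(2n).$$
Now use (2).

(b) Split the SVD as $M=M_1+M_2$. Here the nonzero singular values of $M_1$ exceed $2n^5\delta$, and those of $M_2$ are below $n^{-6}\delta$. Then $\|M_2\|_F\le\theta\delta$ and $\|X-M_1\|_F\le2\delta$.

By Weyl's inequality, $\bar X$ and $M_1$ have the same rank. Hence $\|X-\bar X\|_F\le2\delta$ and $\|M_1-\bar X\|_F\le4\delta$. Using the pseudoinverse identity $M_1=M_1M_1^+M_1$,
$$\mathcal T^\perp M_1=(I-P)(M_1-\bar X)\,M_1^+\,(M_1-\bar X)(I-Q).$$
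This has Frobenius norm at most $16\delta^2/(2n^5\delta)=8\theta\delta$. So $\|\mathcal T^\perp M\|_F\le9\theta\delta$.

The matrices $D_s=\mathcal TM-Z_s$ satisfy $D_0=\mathcal T(M-X)$ and
$$D_{s+1}=\mathcal T\mathcal H\mathcal TD_s-p^{-1}\mathcal T\mathcal P_\Omega\mathcal T^\perp M.$$
By (16), the last of them, $D$, has $\|D\|_F\le n^{-4}\delta+18n\theta\delta$. Consequently
$$\|Z-M\|_F\le\|D\|_F+9\theta\delta\le n^{-3}\delta,\qquad\|Z-\bar X\|_F=\|D_0-D\|_F\le2\delta.$$
Both tests pass. ∎

### 7.2 Forgetting the samples

Define $\mathrm{Blur}_\delta(X)$ as follows. Put $\lambda=n^{16}\delta$. Draw independent standard Gaussian matrices $\Gamma\in\mathbb R^{n_2\times r}$, $\Gamma_1\in\mathbb R^{n_1\times r}$ and $\Gamma_2\in\mathbb R^{r\times n_2}$. Apply Gram–Schmidt to the columns of $X\Gamma+\lambda\Gamma_1$ to obtain $O\in\mathbb R^{n_1\times r}$. Return
$$O\,(O^\top X+\lambda\Gamma_2).$$
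The output has rank at most $r$. For a factored input of rank at most $r$, the cost is $O(nr^2)$.

**Lemma 9.**

**(a)** For every fixed $X$ with $\|X-M\|_F\le\delta$, the laws of $\mathrm{Blur}_\delta(X)$ and $\mathrm{Blur}_\delta(M)$ are within $n^{-15}$ in total variation.

**(b)** With probability at least $1-n^{-15}$, $\|\mathrm{Blur}_\delta(M)-M\|_F\le n^{34}\delta$.

*Proof.* (a) The output is a fixed function of the triple $(\Gamma,\ X\Gamma+\lambda\Gamma_1,\ O^\top X+\lambda\Gamma_2)$. By the chain rule, the relative entropy between its laws for the inputs $X$ and $M$ is
$$\frac{\mathbb E\|(X-M)\Gamma\|_F^2+\mathbb E\|O^\top(X-M)\|_F^2}{2\lambda^2}\le\frac{(r+1)\delta^2}{2\lambda^2}\le n^{-31}.$$
Apply Pinsker's inequality.

(b) Let $V_0\in\mathbb R^{n_2\times r}$ have orthonormal columns whose span contains the row space of $M$. Then $\Gamma_0=V_0^\top\Gamma$ is a square standard Gaussian matrix, and $M=M\Gamma\Gamma_0^{-1}V_0^\top$. Since $(I-OO^\top)(M\Gamma+\lambda\Gamma_1)=0$,
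$$\|\mathrm{Blur}_\delta(M)-M\|_F\le\lambda\big(\|\Gamma_1\|_F\|\Gamma_0^{-1}\|+\|\Gamma_2\|_F\big).$$
The norm of row $i$ of $\Gamma_0^{-1}$ is the reciprocal of the distance from column $i$ of $\Gamma_0$ to the span of the other columns. That distance is distributed as the absolute value of a standard normal variable. So $\|\Gamma_0^{-1}\|\le\sqrt r\,n^{16}$, except with probability $rn^{-16}\le n^{-15}/2$.

Each of $\Gamma_1,\Gamma_2$ has at most $n^2/4$ entries, so both have Frobenius norm at most $n$ except with exponentially small probability. On these events the error is at most $n^{18}\lambda=n^{34}\delta$. ∎

### 7.3 The algorithm and its analysis

Set $X_0=0$ and
$$\delta_j=n^{2-j}\max_{(a,b)\in\Omega}|M_{ab}|.$$
If no nonzero entry is observed, let all iterates be zero. Otherwise, in epoch $j=0,1,2,\dots$, run $\mathrm{Local}(X_j,\delta_j)$. If it accepts, let $X_{j+1}$ be its output. If it rejects, set
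$$X_{j+1}=\mathcal A_\omega\big(\mathrm{Blur}_{\delta_j}(X_j)\big).$$

For good $\omega$, every epoch costs $O(mr\log^6n)$ by Proposition 7. Also $\delta_0\le n^2\|M\|_F$, and (15) applied to $M$ gives $\|X_0-M\|_F\le\delta_0$. It remains to show that, with high probability, $\|X_j-M\|_F\le\delta_j$ for all $j$.

Let $\mathcal D$ be the set of critical scales of the form $|M_{ab}|n^h$ with $M_{ab}\ne0$ and $h\in\mathbb Z$. This set is deterministic. Each pair consisting of an entry and a nonzero singular value contributes at most 12 scales. Hence
$$|\mathcal D|\le12rn_1n_2\le2n^3.$$
For $\delta\in\mathcal D$ define
$$g_\delta(\omega)=\Pr\Big(\big\|\mathcal A_\omega(\mathrm{Blur}_\delta(M))-M\big\|_F>\delta/n\ \Big|\ \omega\Big).$$
The starting point $\mathrm{Blur}_\delta(M)$ is independent of $\omega$. So Lemma 9(b), Theorem 2 with $N=0$, and Markov's inequality give
$$\mathbb E\,g_\delta(\omega)\le n^{-15}+4^{-T}n^{70}\le2n^{-15}.\tag{17}$$

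Now fix a good $\omega$. This fixes all the scales $\delta_j$, and they are distinct. Condition on any history before epoch $j$ for which $\|X_j-M\|_F\le\delta_j$.

By Lemma 8, the bound $\|X_{j+1}-M\|_F\le\delta_{j+1}$ can fail only if Local rejects, and then $\delta_j\in\mathcal D$. Under the conditioning, $X_j$ is a fixed matrix and the internal randomness of the epoch is fresh. By Lemma 9(a), the conditional probability of failure is therefore at most $g_{\delta_j}(\omega)+n^{-15}$.

Sum over the possible first failing epochs. Given a good $\omega$, the probability that any epoch fails is at most
$$\sum_{\delta\in\mathcal D}\big(g_\delta(\omega)+n^{-15}\big).$$
Average over $\omega$, use (17), and add the probability that $\omega$ is not good. The total failure probability is at most
$$2n^3\cdot3n^{-15}+2n^{-12}\le n^{-10}.$$
Outside this event, $\|X_j-M\|_F\le\delta_j\le n^{2-j}\|M\|_F$ for all $j$. This proves Theorem 1. ∎
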